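# The Secondary Term in Triple Shifted Sums of Divisor Functions

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

### 1.1. Additive Divisor Problems and the Square-Root Barrier

Let $d_k(n)$ be the coefficients of $\zeta(s)^k$, and write $d=d_2$. A central problem in analytic number theory is to evaluate
$$\sum_{n\le X}d_k(n)d_l(n+h) \tag{1.1.1}$$
with a good error term, since these sums make up the off-diagonal part of the moments of the zeta function. The conjecture of Conrey and Gonek [CG] predicts an error $O(X^{1/2+\varepsilon})$. For $k,l\ge3$ this is far out of reach; see Walsh [Wa] and Hamieh and Vo [HV] for recent work. More is known on average over $h$, through the work of Baier, Browning, Marasingha and Zhao [BBMZ] and of Matomäki, Radziwiłł and Tao [MRT].

Averaging over $h$ against a third arithmetic function gives a *triple shifted sum*. Such sums were studied by Browning [Br] and Blomer [Bl] for divisor functions, and by Lin [Li] and Lü [Lü] for cusp forms. For three holomorphic cusp forms, Hulse [Hu] and Hulse, Kuan, Lowry-Duda and Walker [HKLW] continued the associated Dirichlet series and found square-root cancellation in both variables. The spectral arguments in these works need two of the three factors to have degree two.

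With only one factor of degree two, the available tool is the circle method. The exponential sum of degree two is $O(X^{1/2+\varepsilon})$ on the minor arcs, and the other two have $L^2$-norm $O(X^{1/2+\varepsilon})$. This bounds the minor arcs by $X^{3/2+\varepsilon}$, against a main term of order $X^2$. Each sum is being credited with square-root cancellation, so taking absolute values cannot be expected to give more. The asymptotic large sieve of Conrey, Iwaniec and Soundararajan [CIS] stops at the same point, and we know of no published estimate that passes it when two factors are higher divisor functions.

It is not clear in advance what lies at this barrier. If the errors in (1.1.1) had independent signs, the error in the triple sum would be about $X^{1+\varepsilon}$. On the other hand, Conrey and Keating [CK] have argued heuristically that averages of these errors against divisor-like weights produce further main terms, which they call Type II terms.

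### 1.2. Triple Shifted Divisor Sums

We decide this question for the triples of degrees $(3,3,2)$, $(4,3,2)$ and $(5,3,2)$. Let $V$ be the plane $v_1+v_2+v_3=0$ in $\mathbb R^3$, with measure $dv=dv_1dv_2$, and let $\mathcal L=V\cap\mathbb Z^3$. Let $W$ be a smooth function on $V$ with compact support avoiding the three lines $v_i=0$. Put
$$S_k(X)=\sum_{v\in\mathcal L}d_k(|v_1|)\,d_3(|v_2|)\,d(|v_3|)\,W(v/X).$$
This includes the sums over $a+b=c$ with the three divisor functions in any order.

For a triple $\mathbf A=(A_1,A_2,A_3)$ of positive integers, let $g(\mathbf A)$ be their greatest common divisor and let $\Lambda_{\mathbf A}=\{v\in\mathcal L: A_i\mid v_i\}$. Define
$$K(v)=\int_{-\infty}^{\infty}\frac{dy}{\sqrt{|y(y+1)(v_1y-v_2)|}}$$
and
$$\mathfrak S_k=\prod_p\Big(1-\frac1{\sqrt p}\Big)^4\Big(1-\frac1p\Big)^{2k-2}\sum_{A_1,A_2,A_3\mid p^\infty}d_{k-1}(A_1)d(A_2)\sqrt{\frac{g(\mathbf A)}{A_1A_2A_3}}\int_{\Lambda_{\mathbf A}\otimes\mathbb Z_p}\frac{dw_1\,dw_2}{|w_1w_2w_3|_p^{1/2}}.$$
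We will see that this product converges absolutely, so $\mathfrak S_k>0$.

**Theorem 4.3.1.** *Let $k=3,4,5$ and let $N=6,12,30$ respectively. There are polynomials $P_1,P_2$, depending on $k$ and $W$, such that for $X\ge1$*
$$S_k(X)=X^2P_1(\log X)+X^{3/2}P_2(\log X)+O_{W,\varepsilon}\big(X^{3/2-1/N+\varepsilon}\big).$$
*The degree of $P_2$ is at most $2k-2$, and its coefficient of degree $2k-2$ is*
$$\frac{\zeta(\tfrac12)^4\,\mathfrak S_k}{4^k\,(k-1)!\,(k-2)!}\int_VW(v)K(v)\,dv. \tag{1.2.1}$$

The first term is the classical one. If $W\ge0$ is not identically zero, then (1.2.1) is positive. So the exponent $3/2$ given by the circle method is the true one, and a second main term accounts for it. The remaining error exponents are $4/3$, $17/12$ and $22/15$.

To prove this we attach a complex variable to each of the $k+5$ factors in
$$x_1\cdots x_k\pm y_1y_2y_3\pm z_1z_2=0.$$
If all but one factor of each monomial are fixed, the solutions form a planar lattice. Such a lattice is a scalar multiple of its symplectic dual. Poisson summation therefore returns a sum over the same equation, and acts on the complex variables by a reflection. This is carried out in Chapter 2.

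In Chapter 3 we expand the dual sum in Dirichlet characters, as in [CIS], and control it by the eighth moment of Dirichlet $L$-functions. In Chapter 4 we combine the reflected region with its permutations by means of Bochner's tube theorem [Bo]. The resulting convex hull passes the barrier by exactly
$$\frac1N=\frac1k+\frac13+\frac12-1 .$$

The combination of reflections with Bochner's theorem comes from the theory of multiple Dirichlet series, in particular from Diaconu, Goldfeld and Hoffstein [DGH]. It also produces a secondary term in the third moment of quadratic $L$-functions [DGH, DW]. Bochner's theorem was applied to shifted sums of degree two by Hoffstein and Hulse [HH] and Hulse [Hu]. The factor $\zeta(\frac12)^4$ is familiar from Zagier's regularized integral of three Eisenstein series [Za], which corresponds to the degrees $(2,2,2)$.

### 1.3. Limitations and Further Questions

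Our reflection and the permutations of the variables generate a Weyl group of type $E_{k+3}$. We apply the reflection only once, and we do not obtain a complete expansion. The root system suggests further terms $X^{4/3},X^{5/4},\dots$, and it would be interesting to isolate them.

The gain $1/N$ vanishes for the degrees $(6,3,2)$ and $(4,4,2)$, where the group is affine. We prove nothing in those cases. The second of them underlies the eighth moment of Dirichlet $L$-functions. We also obtain no information about (1.1.1) for an individual shift.

## 2. THE SERIES $Z(\mathbf s)$ AND ITS REFLECTION

### 2.1. The Region of Absolute Convergence

In this chapter we construct a multiple Dirichlet series and compute the effect of Poisson summation on it. Write $(n_1,n_2,n_3)=(k,3,2)$ and $\mathbf s=(s_{ij})\in\mathbb C^{k+5}$, where $1\le i\le3$ and $1\le j\le n_i$. Given $i$, we denote the other two indices by $i',i''$.

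Let $\Phi$ be a smooth even function on $V\setminus\{0\}$, homogeneous of degree zero, which vanishes in a fixed conical neighborhood of the three lines. Let $\|\Phi\|_B$ be its $C^B$-norm on the unit circle $v_1^2+v_2^2=1$. We define
$$Z(\mathbf s)=Z(\mathbf s;\Phi)=\sum_{0\ne v\in\mathcal L}\Phi(v)\prod_{i=1}^3\ \sum_{x_1\cdots x_{n_i}=|v_i|}\ \prod_{j}x_j^{-s_{ij}}. \tag{2.1.1}$$
Put $\nu_i(\mathbf s)=\min_j\Re s_{ij}$ and $\nu(\mathbf s)=\nu_1+\nu_2+\nu_3$. The series converges absolutely on the convex tube
$$\Omega_0=\{\nu(\mathbf s)>2\}.$$
It is invariant under permutations of $s_{i1},\dots,s_{in_i}$ for each $i$.

For two-element sets $I\subset\{1,\dots,k\}$ and $J\subset\{1,2,3\}$, let
$$\theta_{I,J}=\sum_{j\in I}s_{1j}+\sum_{j\in J}s_{2j}+s_{31}+s_{32}-2.$$
All poles that we meet will lie on the following hyperplanes:

1. $s_{ij}-s_{ij'}\in\{0,1\}$, with $j\ne j'$;
2. $s_{1j}+s_{2j'}+s_{3j''}\in\{1,2\}$;
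3. $\theta_{I,J}=1$.

Let $\Pi$ be the product of their equations, each hyperplane taken once. We call a function $F$, linear in $\Phi$, *tame* on a tube if $\Pi F$ is holomorphic there and, whenever $\Re\mathbf s$ is confined to a compact subset of the base,
$$\Pi F\ll(1+|\mathbf s|)^B\|\Phi\|_B \tag{2.1.2}$$
for some $B$. In particular $Z$ is tame on $\Omega_0$.

**Lemma 2.1.1.** *Suppose that two functions are tame on two open convex tubes and agree on a nonempty open set. Then they have a common tame extension to the convex hull of the union.*

*Proof.* The intersection is convex, so the functions agree on all of it. Bochner's theorem states that a holomorphic function on a connected open tube extends to the convex hull ([Bo]; [Hö, Theorem 2.5.10]). Apply it to $\Pi F$.

For the bound, shrink the bases to intersecting, relatively compact convex sets, and divide by $\prod(s_{ij}+C)^B$ with $C$ large. We obtain a bounded function $G$. If $|c|>\sup|G|$, then $1/(G-c)$ also extends. Hence the extension of $G$ omits $c$ and has the same bound. ∎

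### 2.2. The Lattice Sums

Set
$$u=s_{11}+s_{21}+s_{31}-1,\qquad \phi(v)=\Phi(v)\prod_i|v_i|^{-s_{i1}}.$$
Then $\phi$ is smooth away from the origin and homogeneous of degree $-1-u$. We use the Fourier transform
$$\hat f(w)=\int_Vf(v)e^{2\pi i[v,w]}\,dv,\qquad [v,w]=v_1w_2-v_2w_1 .$$
With respect to this pairing, the dual of a lattice $\Lambda$ of covolume $D$ is $D^{-1}\Lambda$.

Choose a smooth, compactly supported cutoff equal to $1$ near the origin and vanishing at all other points of $\mathcal L$. Use it to write $\phi=\phi_0+\phi_\infty$, with $\phi_0$ compactly supported. Integration by parts continues $\hat\phi_\infty(w)$ to all $\mathbf s$ for $w\neq0$, and gives
$$\hat\phi_\infty(w)\ll(1+|\mathbf s|)^r\|\Phi\|_r\,|w|^{-r}\qquad(r>1-\Re u). \tag{2.2.1}$$
For $\Re u<1$ the function $\phi$ is locally integrable. Away from the origin its Fourier transform is $\hat\phi=\hat\phi_0+\hat\phi_\infty$. This is smooth, even and homogeneous of degree $u-1$. On the unit circle it is holomorphic in $\mathbf s$, and it and its derivatives satisfy bounds of the form (2.1.2).

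The next lemma is a form of Epstein's functional equation.

**Lemma 2.2.1.** *Let $\Lambda\subset\mathcal L$ have covolume $D$, and put $\zeta(\Lambda,\phi)=\sum_{0\ne v\in\Lambda}\phi(v)$ for $\Re u>1$. Then $(u-1)\zeta(\Lambda,\phi)$ is entire. For $|\Re u|<3$ it is $O(D^4(1+|\mathbf s|)^6\|\Phi\|_5)$, locally uniformly in $\Re\mathbf s$. For $\Re u<-1$,*
$$\zeta(\Lambda,\phi)=D^{-u}\sum_{0\neq w\in\Lambda}\hat\phi(w).$$

*Proof.* For $\Re u>1$, Poisson summation gives
$$\zeta(\Lambda,\phi)=\frac1D\int_V\phi_\infty+\frac1D\sum_{0\ne w\in D^{-1}\Lambda}\hat\phi_\infty(w).$$
In polar coordinates the integral continues with at most a simple pole at $u=1$, and equals $-\hat\phi_0(0)$ for $\Re u<1$. The sum is entire by (2.2.1), and $r=5$ gives the bound.

For $\Re u<-1$, the function $\phi_0$ is continuous and vanishes on $\mathcal L$. Also $\hat\phi_0(w)\ll|w|^{\Re u-1}$ at infinity. Poisson summation shows that the sum of $\hat\phi_0$ over $D^{-1}\Lambda$ is zero. Hence $\zeta(\Lambda,\phi)=D^{-1}\sum_{0\ne w\in D^{-1}\Lambda}\hat\phi(w)$, and homogeneity completes the proof. ∎

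### 2.3. The Reflection

Grouping all but the first factor of each $v_i$ in (2.1.1), we have
$$Z(\mathbf s)=\sum_{\mathbf A}\tau_1(A_1)\tau_2(A_2)\tau_3(A_3)\,\zeta(\Lambda_{\mathbf A},\phi),\qquad \tau_i(A)=\sum_{x_2\cdots x_{n_i}=A}\ \prod_{j\ge2}x_j^{s_{i1}-s_{ij}}. \tag{2.3.1}$$
The image of $\mathcal L$ in $\prod_i\mathbb Z/A_i\mathbb Z$ consists of the triples whose sum vanishes modulo $g(\mathbf A)$. So $\Lambda_{\mathbf A}$ has covolume $A_1A_2A_3/g(\mathbf A)$.

Define an affine involution $\mathbf s\mapsto\mathbf z$ by
$$z_{i1}=s_{i1}-\tfrac23u,\qquad z_{ij}=s_{ij}+\tfrac13u\quad(j\ge2). \tag{2.3.2}$$
Then $z_{11}+z_{21}+z_{31}=1-u$. Moreover $\tau_i(A)A^{-u}=\tau_i^*(A)$, where $\tau_i^*$ is $\tau_i$ with $\mathbf z$ in place of $\mathbf s$. Inserting Lemma 2.2.1 into (2.3.1) gives the following.

**Proposition 2.3.1.** *The function $Z$ is tame on*
$$\Omega_1=\{|\Re u|<3,\ \ \Re(s_{ij}-s_{i1})>7\text{ for all }i\text{ and all }j\ge2\},$$
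*which meets $\Omega_0$. In the part of $\Omega_1$ where $\Re u<-1$, we have the absolutely convergent expansion*
$$Z(\mathbf s)=\sum_{\mathbf A}g(\mathbf A)^u\prod_i\tau_i^*(A_i)\sum_{0\ne w\in\Lambda_{\mathbf A}}\hat\phi(w)=Z^*+Z_1+Z_2+Z_3. \tag{2.3.3}$$
*Here $Z^*$ collects the terms with $w_1w_2w_3\ne0$, and $Z_i$ those with $w_i=0$.*

## 3. THE DUAL SERIES

### 3.1. The Contribution of the Lines

In this chapter we continue the four terms of (2.3.3). Throughout, $\nu_i$ and $\nu$ are evaluated at $\mathbf z$, and $\kappa=z_{31}-z_{32}$. We will always have $\nu>1$, and hence $\Re u<0$.

Write $g^u=\sum_{r\mid g}\eta(r)$, where $\eta$ is multiplicative with $\eta(p^a)=p^{au}-p^{(a-1)u}$. Then $|\eta(r)|\le d(r)$.

The poles in this chapter will lie on hyperplanes of the forms
$$z_{ij}=z_{ij'},\qquad z_{ij}-z_{i1}=1,\qquad z_{1j}+z_{2j'}+z_{32}=2.$$
By (2.3.2), each of these divides $\Pi$. The last one is of type 3 when $j,j'\ge2$, and no other is of type 3.

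We need an elementary fact about the complete symmetric polynomials $h_l=h_l(y_1,\dots,y_n)$, where $n\le5$ and $|y_j|\le Y$. They satisfy the linear recurrence associated to $\prod_j(1-y_jT)$. Therefore, for $a\ge0$,
$$\prod_j(1-y_jT)\sum_{l\ge0}h_{a+l}T^l=\sum_{l<n}c_lT^l,\qquad c_l\ll(a+1)^nY^{a+l}. \tag{3.1.1}$$

**Proposition 3.1.1.** *The functions $Z_1,Z_2,Z_3$ are tame on the convex tube*
$$\Omega^+=\{\nu>1,\ \ \Re z_{ij}>\Re z_{i1}\text{ for }i=1,2\text{ and }j\ge2\},$$
*and they have no poles of type 3.*

*Proof.* Let $w^{(i)}$ generate the points of $\mathcal L$ on the line $w_i=0$. Those in $\Lambda_{\mathbf A}$ are the multiples of $\operatorname{lcm}(A_{i'},A_{i''})\,w^{(i)}$. Thus
$$Z_i=2\hat\phi(w^{(i)})\zeta(1-u)\sum_{A',A''}\frac{\tau^*_{i'}(A')\tau^*_{i''}(A'')}{\operatorname{lcm}(A',A'')^{1-u}}\sum_{r\mid(A',A'')}\eta(r)\sum_A\tau_i^*(rA).$$
Put $\delta=\Re z_{31}-\nu_3\ge0$. On $\Omega^+$ we have $1-\Re u=\nu+\delta$, and $\tau_1^*(A),\tau_2^*(A)\ll A^\varepsilon$, while $\tau_3^*(A)=A^\kappa\ll A^\delta$.

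For $i=1,2$, (3.1.1) with $T=1$ shows that the innermost sum is $\prod_{j\ge2}\zeta(z_{ij}-z_{i1})$ times a holomorphic function which is $O(r^\varepsilon)$. For $i=3$ it equals $\zeta(-\kappa)r^\kappa$.

In each case, once the zeta factors are removed, the term indexed by $A',A''$ is $O(\operatorname{lcm}(A',A'')^{-\nu+\varepsilon})$. This is summable because $\nu>1$. ∎

### 3.2. The Expansion in Dirichlet Characters

The only arithmetic estimate that we require is the eighth moment bound
$$\sum_{q\le Q}\ \sum_{\chi\bmod q}\int_{-T}^T|L(\sigma+it,\chi)|^8\,dt\ll(QT)^{2+\varepsilon}, \tag{3.2.1}$$
for $Q,T\ge1$ and $\sigma$ in a compact subset of $[\frac12,\infty)\setminus\{1\}$. The $Q$-aspect is due to Huxley [Hux].

For primitive characters, (3.2.1) is the standard consequence of the approximate functional equation, which represents $L^4$ by sums of length $(QT)^{2+\varepsilon}$, and the hybrid large sieve [IK, Chapter 7]. A primitive character of conductor $q_0$ induces at most $Q/q_0$ characters in (3.2.1), and the missing Euler factors are $O(Q^\varepsilon)$. This gives the stated form.

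**Proposition 3.2.1.** *The function $Z^*$ is tame on each of the convex tubes*
$$\Omega_2=\{\nu>2\},\qquad \Omega_3=\{\nu>1,\ \Re\kappa>1\}.$$

*Proof.* The total contribution of a given $w$ to $Z^*$ is $O(|w|^{-\nu+\varepsilon})$, up to a factor of the form (2.1.2). This settles $\Omega_2$.

Now work in $\Omega_2\cap\Omega_3$, where $\nu_3=\Re z_{32}$. Expand $g^u$ by means of $\eta$, and write $w=rm$. For $i=1,2$ define
$$\rho_{i,r}(m)=\sum_{\substack{x_1\cdots x_{n_i}=r|m|\\ x_1\mid m}}\ \prod_jx_j^{-z_{ij}}.$$
Then
$$\sum_{A\mid m_i}\tau_i^*(rA)=|rm_i|^{z_{i1}}\rho_{i,r}(m_i),\qquad \sum_{A\mid m_3}\tau_3^*(rA)=|rm_3|^\kappa\sum_{q\mid m_3}q^{-\kappa}.$$
Consequently
$$Z^*=\sum_{r,q}\frac{\eta(r)}{r^{z_{32}}q^{\kappa}}\sum_{\substack{m\in\mathcal L,\ m_1m_2\ne0\\ q\mid m_1+m_2}}\Psi(m)\rho_{1,r}(m_1)\rho_{2,r}(m_2),$$
where
$$\Psi(m)=\hat\phi(m)|m_1|^{z_{11}}|m_2|^{z_{21}}|m_3|^\kappa.$$
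The function $\Psi$ is even and homogeneous of degree $-z_{32}$. It vanishes when $m_3=0$, so we were free to include those terms.

Let
$$\psi_\pm(t)=\int_0^\infty\Psi(\pm y,1,\mp y-1)\,y^{t-1}\,dy.$$
This is holomorphic for $-\Re z_{11}<\Re t<\Re(z_{21}+z_{32})$, and in particular in the strip
$$-\nu_1<\Re t<\nu_2+\nu_3. \tag{3.2.2}$$
The only singularity of the integrand in $(0,\infty)$ is the factor $|1-y|^\kappa$. Split the integral at $|1-y|=(1+|t|)^{-1}$ and integrate by parts. In closed substrips this gives
$$\psi_\pm(t)\ll(1+|t|)^{-1-\Re\kappa}(1+|\mathbf s|)^B\|\Phi\|_B. \tag{3.2.3}$$

Take out $\ell=(m_1,q)$, which also divides $m_2$, and rename $q/\ell$ as $q$. Detecting the remaining congruence with characters and applying Mellin inversion, we obtain
$$Z^*=\sum_\pm\sum_{r,\ell,q}\frac{2\eta(r)}{(r\ell)^{z_{32}}(\ell q)^\kappa\varphi(q)}\sum_{\chi\bmod q}\frac{\chi(\mp1)}{2\pi i}\int_{(c)}\psi_\pm(t)D_1(t,\chi)D_2(z_{32}-t,\bar\chi)\,dt. \tag{3.2.4}$$
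Here $\nu_1+c>1$, $\nu_2+\nu_3-c>1$, and
$$D_i(t,\chi)=\sum_{m\ge1}\rho_{i,r}(\ell m)\chi(m)m^{-t}.$$

With $y_j=p^{-z_{ij}}$ and $h_{-1}=0$, we have $\rho_{i,p^a}(p^b)=h_{a+b}-y_1^{b+1}h_{a-1}$. By (3.1.1), it follows that
$$D_i(t,\chi)=E_i(t,\chi)\prod_jL(z_{ij}+t,\chi). \tag{3.2.5}$$
The factor $E_i$ is a Dirichlet polynomial, and it is $O((r\ell)^{-\nu_i+\varepsilon})$ when $\nu_i+\Re t\ge0$. Throughout (3.2.2), the sums over $r$ and $\ell$ in (3.2.4) are therefore dominated by $\sum(r\ell)^{-\nu+\varepsilon}$.

Now let $\mathbf z$ be any point of $\Omega_3$. Choose $c$, locally constant in $\Re\mathbf z$, such that
$$\nu_1+c>\tfrac12,\qquad \nu_2+\nu_3-c>\tfrac12,$$
and such that none of the $L$-functions is evaluated on the line $\Re=1$. There are $k+3\le8$ of them, so their product is at most $1+\sum|L|^8$ in absolute value. By (3.2.1) and (3.2.3), the part of (3.2.4) with $q\asymp Q$ and $1+|t|\asymp T$ is
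$$\ll(QT)^{1-\Re\kappa+\varepsilon}(1+|\mathbf s|)^{B}\|\Phi\|_B$$
for some $B$. This is summable over dyadic $Q$ and $T$.

For non-principal $\chi$, the integral does not depend on $c$. For principal $\chi$, add the residues at those poles $t=1-z_{1j}$ which lie to the right of the line. Also subtract the residues at those poles $t=z_{2j}+z_{32}-1$ which lie to its left. By Cauchy's theorem the result is independent of $c$, and it agrees with the original integral when $\nu>2$.

These poles lie in (3.2.2) because $\nu>1$. Each residue is a product of zeta values and of a holomorphic factor which is $O(q^\varepsilon(r\ell)^{-\nu_1-\nu_2+\varepsilon})$ times a bound of the form (2.1.2). The zeta values have simple poles on distinct hyperplanes $z_{ij}=z_{ij'}$ or $z_{1j}+z_{2j'}+z_{32}=2$. The sum of the residues over $r,\ell,q$ is thus tame, and the proposition follows. ∎

## 4. CONTINUING THE TRIPLE SUM

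### 4.1. Passing to the Convex Hull

In this chapter we assemble these regions, compute the residue at the poles of type 3, and deduce the theorem. We write $\mathbf s(s)$ for the point with all coordinates equal to $s/3$.

**Proposition 4.1.1.** *The function $Z$ is tame on a permutation-invariant convex tube $\Omega$ which contains $\Omega_0$, $\Omega_3\cap\Omega^+$, and all points $\mathbf s(s)$ with $\Re s>\frac32-\frac1N$. The factors of type 1 may be omitted from $\Pi$.*

*Proof.* Apply Lemma 2.1.1 successively along the chain
$$\Omega_0,\qquad\Omega_1,\qquad\Omega_2\cap\Omega^+,\qquad\Omega_3\cap\Omega^+.$$
Consecutive members intersect, since the part of $\Omega_1$ with $\Re u<-1$ lies in $\Omega_2\cap\Omega^+$. Tameness on them follows from Propositions 2.3.1, 3.1.1 and 3.2.1. Since $Z$ is symmetric on $\Omega_0$, we may then adjoin the permutations of the resulting tube, one at a time. Call the final convex hull $\Omega$.

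The closure of $\Omega_3\cap\Omega^+$ contains the point
$$z_{1j}=z_{2j}=\tfrac12,\qquad z_{31}=1,\qquad z_{32}=0.$$
At this point $u=-1$, so (2.3.2) gives
$$\sum_i\frac1{n_i}\sum_js_{ij}=\sum_i\frac1{n_i}\sum_jz_{ij}+1-\sum_i\frac1{n_i}=\frac32-\frac1N.$$
Averaging over permutations gives a point of $\overline\Omega$ at which $s_{ij}$ depends only on $i$, and whose three values have sum $\frac32-\frac1N$.

All our tubes are invariant under $s_{ij}\mapsto s_{ij}+c_i$ when $c_1+c_2+c_3=0$. Hence $\mathbf s(\frac32-\frac1N)\in\overline\Omega$. Joining this point to $\Omega_0$ gives the claim about $\mathbf s(s)$.

Finally, each hyperplane of type 1 meets $\Omega_0$, where $Z$ is holomorphic. Its intersection with $\Omega$ is convex, so $\Pi Z$ vanishes on all of it. We may divide by its equation, and Cauchy's estimate preserves (2.1.2). ∎

### 4.2. The Residue at the New Poles

By symmetry it is enough to consider
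$$\theta=\theta_{\{1,2\},\{1,2\}}=z_{12}+z_{22}+z_{32}-1.$$
Put
$$a_i=z_{i2}-z_{i1},\qquad b_{ij}=z_{ij}-z_{i2}=s_{ij}-s_{i2}\quad(j\ge3).$$
On the hyperplane $\theta=1$ we have
$$u=a_1+a_2+a_3-1,\qquad s_{ij}-s_{i1}=1+b_{ij}-a_{i'}-a_{i''}. \tag{4.2.1}$$
Let $\mathcal C$ be the convex part of this hyperplane where $\Re a_i<0.51$ and $\Re b_{ij}>-0.01$. It contains $\mathbf s(\frac32)$, at which $u=a_i=\frac12$ and $b_{ij}=0$. On $\mathcal C$ define
$$\mathcal J=2\int_{-\infty}^\infty\hat\phi(1,y,-1-y)\,|y|^{-a_2}|1+y|^{-a_3}\,dy.$$
At infinity the integrand is $O(|y|^{\Re a_1-2})$, so $\mathcal J$ is holomorphic.

**Proposition 4.2.1.** *On $\mathcal C\cap\Omega$, the restriction of $(\theta-1)Z$ is*
$$\mathcal R=\mathcal J\,\mathcal H\,\zeta(1-u)\prod_{i=1}^3\bigg(\zeta(1-a_i)\prod_{j=3}^{n_i}\zeta(1+s_{ij}-s_{i1})\,\zeta(1+s_{ij}-s_{i2})\bigg).$$
*Here $\mathcal H$ is an Euler product which converges absolutely and is holomorphic on $\mathcal C$. Its value at $\mathbf s(\frac32)$ is $\mathfrak S_k$.*

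*Proof.* We first compute the residue of $Z^*$ when $\Re a_i<-1$ and $\Re b_{ij}>1$. These conditions define an open subset of $\mathcal C\cap\Omega_3$, and we may approach it from $\Omega_2$ by letting $\theta\to1^+$.

Put $F(w)=\hat\phi(w)\prod_i|w_i|^{-a_i}$. This is continuous away from the origin, homogeneous of degree $-1-\theta$, and zero on the three lines. Expanding $g^u$ as before, we have
$$Z^*=\sum_{r,\mathbf x}\eta(r)\prod_i\Big(x_{i1}^{a_i}\prod_{j\ge3}x_{ij}^{-b_{ij}}\Big)\sum_{0\neq w\in\Lambda(r,\mathbf x)}F(w).$$
Here $\mathbf x$ runs over all the factors except the $x_{i2}$. The lattice $\Lambda(r,\mathbf x)\subset r\mathcal L$ is defined by the conditions
$$x_{i1}\operatorname{lcm}(r,x_{i3}\cdots x_{in_i})\mid w_i .$$

The inner sum, multiplied by $\theta-1$, is $O(r^{-2})$ and tends to $\mathcal J/\operatorname{covol}\Lambda(r,\mathbf x)$. By dominated convergence, the residue is $\mathcal J$ times an absolutely convergent sum of densities. This sum factors as $\prod_p\sigma_p$, where
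$$\sigma_p=\sum_{A_1,A_2,A_3\mid p^\infty}g(\mathbf A)^u\prod_i\tau_i^*(A_i)\int_{\Lambda_{\mathbf A}\otimes\mathbb Z_p}\prod_i|w_i|_p^{-a_i}\,dw. \tag{4.2.2}$$

We now estimate $\sigma_p$ on all of $\mathcal C$. Put $\xi_0=p^{u-1}$ and $\xi_i=p^{a_i-1}$, so that $|\xi_0|\le p^{-0.47}$ and $|\xi_i|\le p^{-0.49}$. Let $I_{i,l}$ be the integral of $\prod_i|w_i|_p^{-a_i}$ over $M_{i,l}=\{w\in\mathcal L\otimes\mathbb Z_p:p^l\mid w_i\}$. Multiplying the domain by $p$ multiplies the integral by $\xi_0$. Separating primitive from imprimitive vectors gives
$$I_{i,0}=\frac{1-p^{-1}}{1-\xi_0}\Big(1-\frac2p+\Big(1-\frac1p\Big)\sum_{n=1}^3\frac{\xi_n}{1-\xi_n}\Big)$$
and
$$I_{i,l}=\xi_0I_{i,l-1}+\Big(1-\frac1p\Big)^2\frac{\xi_i^l}{1-\xi_i}\qquad(l\ge1).$$
In particular $I_{i,l}\ll(l+1)\max(|\xi_0|,|\xi_i|)^l$.

Suppose that $\mathbf A$ has valuations $\alpha_i\ge\alpha_{i'}\ge\alpha_{i''}$. Then $\Lambda_{\mathbf A}\otimes\mathbb Z_p=p^{\alpha_{i'}}M_{i,\alpha_i-\alpha_{i'}}$. Using (4.2.1), the corresponding term of (4.2.2) is
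$$\ll(1+\alpha_i)^{B}p^{0.01(\alpha_1+\alpha_2+\alpha_3)}\max\big(p^{-1},|\xi_{i'}\xi_{i''}|\big)^{\alpha_i-\alpha_{i'}}\,|\xi_{i''}/p|^{\alpha_{i'}-\alpha_{i''}}\,|\xi_0/p|^{\alpha_{i''}}.$$
So $\sigma_p$ is holomorphic on $\mathcal C$, and the terms with $A_1A_2A_3>p$ contribute $O(p^{-4/3})$.

The term with $A_1A_2A_3=1$ is
$$1+\sum_{n=0}^3(\xi_n+\xi_n^2)+\xi_0(\xi_1+\xi_2+\xi_3)-\frac3p+O(p^{-4/3}).$$
The terms with $A_1A_2A_3=p$ give
$$\sum_i\Big(1+\sum_{j\ge3}p^{-b_{ij}}\Big)\Big(\frac1p+\xi_{i'}\xi_{i''}\Big)+O(p^{-4/3}).$$
Adding these, and using (4.2.1) again, we find
$$\sigma_p=1+\sum_{n=0}^3\xi_n+\sum_{0\le n\le n'\le3}\xi_n\xi_{n'}+\sum_i\sum_{j\ge3}\big(p^{-1-s_{ij}+s_{i1}}+p^{-1-s_{ij}+s_{i2}}\big)+O(p^{-4/3}).$$
Up to $O(p^{-4/3})$, this is the Euler factor of the zeta product in $\mathcal R$. The quotient defines $\mathcal H$. At $\mathbf s(\frac32)$ we have $\tau_i^*(A)=d_{n_i-1}(A)A^{-1/2}$, which gives $\mathcal H=\mathfrak S_k$.

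By analytic continuation, $Z^*$ has residue $\mathcal R$ on the convex set $\mathcal C\cap\Omega_3$. This set meets $\Omega^+$, for instance where $a_1=a_2=\frac14$, $a_3=-2$ and $b_{ij}=1$. There $Z$ and $Z^*$ have the same residue, by Proposition 3.1.1. Since $\mathcal C\cap\Omega$ is convex, the formula holds throughout it. ∎

**Remark 4.2.2.** For the degrees $(2,2,2)$, the series (4.2.2) at $a_i=\frac12$ sums to $(1-p^{-2})(1-p^{-1/2})^{-4}$. This is the Euler factor of $\zeta(\frac12)^4/\zeta(2)$, in agreement with the triple product of Eisenstein series.

### 4.3. The Asymptotic Formula

Replacing $W$ by its even part changes neither $S_k(X)$ nor (1.2.1), so we assume that $W$ is even. Put
$$W_s(v)=\int_0^\infty W(tv)\,t^{s-1}\,dt,\qquad \Phi_s(v)=W_s(v)|v_1v_2v_3|^{s/3}.$$
Then $\Phi_s$ is a weight of the kind fixed in Section 2.1. It is entire in $s$, and each of its norms decays faster than any power of $|s|$ in vertical strips. By Mellin inversion,
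$$S_k(X)=\frac1{2\pi i}\int_{(3)}Z(\mathbf s(s);\Phi_s)X^s\,ds.$$

By Proposition 4.1.1, the integrand is meromorphic for $\Re s>\frac32-\frac1N$ and decays rapidly in vertical strips. Its only possible poles there are at $s=2$ and $s=\frac32$. Shifting the contour gives
$$S_k(X)=X^2P_1(\log X)+X^{3/2}P_2(\log X)+O\big(X^{3/2-1/N+\varepsilon}\big).$$
It remains to compute the leading coefficient of $P_2$.

At $s=\frac32$ we have $\phi=W_{3/2}$. Since $\int_0^\infty t^{-1/2}\cos(2\pi ty)\,dt=\frac12|y|^{-1/2}$, we get
$$\hat\phi(w)=\int_0^\infty\hat W(tw)\,t^{-1/2}\,dt=\frac12\int_VW(v)\,|[v,w]|^{-1/2}\,dv.$$
Hence
$$\mathcal J=\int_VW(v)K(v)\,dv. \tag{4.3.1}$$

To separate the poles which meet at $s=\frac32$, take $s_{ij}=s/3+\epsilon\delta_{ij}$. Here $\epsilon$ is small, $\delta_{3j}=0$, and the other $\delta_{ij}$ are fixed and generic. Write
$$\delta_I=\sum_{j\in I}\delta_{1j},\qquad \Delta_I=\prod_{j\in I,\ j'\notin I}(\delta_{1j'}-\delta_{1j}),$$
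and define $\delta_J,\Delta_J$ in the same way from the $\delta_{2j}$.

The integral of $Z(\mathbf s;\Phi_s)X^{s-3/2}/2\pi i$ over a small fixed circle about $s=\frac32$ is holomorphic in $\epsilon$. Its value at $\epsilon=0$ is $P_2(\log X)$. For $\epsilon\ne0$ we have $\theta_{I,J}=2s-2+\epsilon(\delta_I+\delta_J)$, so the poles are simple. By Proposition 4.2.1 and symmetry, the integral equals
$$\frac1{2\epsilon^{2k-2}}\sum_{I,J}\frac{G_{I,J}(\epsilon)}{\Delta_I\Delta_J}X^{-\epsilon(\delta_I+\delta_J)/2}.$$
The functions $G_{I,J}$ are holomorphic near $0$ and independent of $X$, and
$$G_{I,J}(0)=G:=\zeta(\tfrac12)^4\,\mathfrak S_k\,\mathcal J .$$
Taking the constant term in $\epsilon$, we see that $\deg P_2\le2k-2$ and that the coefficient of degree $2k-2$ is
$$\frac{G}{2^{2k-1}(2k-2)!}\sum_{I,J}\frac{(\delta_I+\delta_J)^{2k-2}}{\Delta_I\Delta_J}. \tag{4.3.2}$$

For $r\ge0$, the residue theorem gives
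$$\sum_I\frac{\delta_I^{\,r}}{\Delta_I}=-\frac1{2(2\pi i)^2}\oint\!\!\oint\frac{(x+y)^r(x-y)^2}{\prod_{j\le k}(x-\delta_{1j})(y-\delta_{1j})}\,dx\,dy,$$
where the integrals are over large circles. Expanding at infinity shows that this vanishes for $r<2k-4$. For $r=2k-4$ it equals
$$\binom{2k-4}{k-2}-\binom{2k-4}{k-3}=\frac{(2k-4)!}{(k-1)!\,(k-2)!}.$$
The corresponding sum over $J$ vanishes for $r<2$ and equals $1$ for $r=2$.

By the binomial theorem, the sum in (4.3.2) is therefore $(2k-2)!/\big(2\,(k-1)!\,(k-2)!\big)$. So (4.3.2) equals $G/\big(4^k(k-1)!\,(k-2)!\big)$. Together with (4.3.1), this completes the proof of our main result.

**Theorem 4.3.1.** *Let $k=3,4,5$ and let $N=6,12,30$ respectively. For $X\ge1$,*
$$\sum_{v\in\mathcal L}d_k(|v_1|)\,d_3(|v_2|)\,d(|v_3|)\,W(v/X)=X^2P_1(\log X)+X^{3/2}P_2(\log X)+O_{W,\varepsilon}\big(X^{3/2-1/N+\varepsilon}\big),$$
*where $P_1,P_2$ are polynomials, $\deg P_2\le2k-2$, and the coefficient of degree $2k-2$ in $P_2$ is*
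$$\frac{\zeta(\tfrac12)^4\,\mathfrak S_k}{4^k\,(k-1)!\,(k-2)!}\int_VW(v)K(v)\,dv .$$
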